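\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\diag}{\operatorname{diag}}

\title{How many periodic orbits does a convex billiard have?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^{d+1}$ be a convex body whose boundary has positive curvature, and let $P_n$ be the number of periodic billiard orbits in $\Omega$ with $n$ reflections. This number is infinite for a ball. For a generic table it is known to be finite, but with no control on its growth.

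We prove that almost every table of class $C^r$, with $3\le r<\infty$, satisfies
\[ P_n\le e^{Cn}. \]
This solves, for convex billiards in every dimension and in the sense of prevalence, Arnold's problem on the typical growth of the number of periodic points. For tables of class $C^\infty$ we obtain the bound $e^{n\varphi(n)}$, where $\varphi$ tends to infinity as slowly as we wish.

For almost every analytic table we show that the exponential rate of $P_n$ is at most the topological entropy, and that the two are equal in the plane.

All these results come from a lower bound on the smallest eigenvalue, in modulus, of the Hessian of the length at a periodic orbit. The bound allows the orbit to come back arbitrarily close to the same boundary point any number of times.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Exponential growth for almost every table}
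The question studied here is the following: if a convex billiard table is chosen at random, how fast does the number of its periodic orbits grow with the number of reflections?

For general maps this question has a long history. Artin and Mazur \cite{AM} proved that for a dense set of maps the number of isolated periodic points grows at most exponentially. Kaloshin \cite{Kal} showed that this property is not generic in the sense of Baire. Arnold \cite{Arn} asked whether it holds with probability one. The answer can be negative if one uses Lebesgue measure on a generic finite-dimensional family \cite{Asa,Ber}. If probability one is understood as \emph{prevalence} \cite{HSY}, Kaloshin and Hunt \cite{KH} obtained the bound $\exp(Cn^{1+\delta})$, for every $\delta>0$. A stretched exponential bound for closed geodesics of typical metrics is due to Canzani and Galkowski \cite{CG}.

These results do not apply to billiards, because a small perturbation of a billiard map is in general not a billiard map. Petkov and Stojanov \cite{PS1,PS2} proved that a generic table has finitely many periodic orbits of each period, all of them nondegenerate. On the other hand, planar tables with periodic orbits degenerate to any given order are dense \cite{Cal}. We know of no earlier bound on the growth which is valid for almost every table.

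Let $d\ge1$. A \emph{table} is a positive function $\rho\in C^3(S^d)$ such that the boundary of
\[ \Omega_\rho=\{tu\,:\,u\in S^d,\ 0\le t\le\rho(u)\}\subset\R^{d+1} \]
has positive principal curvatures. An \emph{$n$-periodic orbit}, $n\ge2$, is a sequence $(x_i)_{i\in\mathbb Z/n}$ of boundary points, with $x_i\neq x_{i+1}$, that obeys the law of reflection at each $x_i$. The period need not be minimal. We denote by $P_n(\rho)$ the number of such sequences.

To define a random table, fix an orthonormal basis $\{Y_\alpha\}$ of spherical harmonics for the uniform probability measure on $S^d$, and write $|\alpha|$ for the degree of $Y_\alpha$. Given a function $\rho_0$ and a nonincreasing sequence of positive weights $(a_\ell)_{\ell\ge0}$, set
\begin{equation}\label{eq:random}
\rho_\omega=\rho_0+\sum_\alpha a_{|\alpha|}\,\omega_\alpha Y_\alpha,
\end{equation}
where the $\omega_\alpha$ are independent and uniform in $[-1,1]$. The series converges normally in $C^r$ if $\sum_\ell a_\ell(1+\ell)^{r+2d}<\infty$. We say that a property holds for \emph{almost every table} $\rho_\omega$ if the event ``$\rho_\omega$ is a table and does not have the property'' has probability zero. The weights below contain an arbitrary factor $a>0$; if $\rho_0$ is a table and $a$ is small, then every $\rho_\omega$ is a table.

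\begin{theorem}\label{thm:main}
Let $r\ge3$ be an integer, $\rho_0\in C^r(S^d)$ and $a_\ell=a(1+\ell)^{-s}$ with $s>r+2d+1$. For almost every table $\rho_\omega$ there is $C>0$ such that
\[ P_n(\rho_\omega)\le e^{Cn}\qquad\text{for all }n\ge2. \]
\end{theorem}

The law of $\rho_\omega-\rho_0$ has compact support in $C^r(S^d)$ and does not depend on $\rho_0$. Therefore the tables with at most exponential growth are prevalent among the tables of class $C^r$. Some tables have to be excluded, since $P_n=\infty$ for a ball.

\subsection{Tables of class $C^\infty$}
To obtain a smooth perturbation, the weights must decay faster than every power. In this case we do not reach an exponential bound, but we come arbitrarily close to it.

\begin{theorem}\label{thm:smooth}
Let $\varphi(n)\to\infty$. There are weights $a_\ell$, decaying faster than every power of $\ell$, such that for every $\rho_0\in C^\infty(S^d)$ almost every table $\rho_\omega$ satisfies
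\[ P_n(\rho_\omega)\le e^{n\varphi(n)}\qquad\text{for all large }n. \]
\end{theorem}

\subsection{Analytic tables and topological entropy}
Bowen \cite{Bow} asked whether the growth rate of the periodic points of a generic diffeomorphism equals its topological entropy. By \cite{Kal} this is false in the sense of Baire. Our next result shows that the formula is true for almost every analytic table in the plane. We denote by $\htop(\rho)$ the topological entropy of the billiard map.

\begin{theorem}\label{thm:analytic}
Let $\rho_0$ be real analytic and $a_\ell=ae^{-s\ell}$ with $s>0$, so that every $\rho_\omega$ is real analytic. For almost every table $\rho_\omega$ we have
\begin{equation}\label{eq:bowen}
\limsup_{n\to\infty}\frac1n\log P_n(\rho_\omega)\le\htop(\rho_\omega).
\end{equation}
If $d=1$, equality holds.
\end{theorem}

For $C^\infty$ surface diffeomorphisms, Burguet \cite{Bur} proved the analogous formula for the saddles whose Lyapunov exponents are bounded away from zero. In \eqref{eq:bowen} all periodic orbits are counted, including the elliptic and the weakly hyperbolic ones.

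\subsection{How degenerate can a periodic orbit be?}
Writing $x_i=\rho(u_i)u_i$, we identify the $n$-periodic orbits with the critical points of the length
\[ L_\rho(u)=\sum_{i\in\mathbb Z/n}\big|\rho(u_{i+1})u_{i+1}-\rho(u_i)u_i\big|,\qquad u\in(S^d)^n,\quad u_i\ne u_{i+1}. \]
Let $\gamma_n(\rho)$ be the smallest modulus of an eigenvalue of the Hessian of $L_\rho$ at a critical point. The three theorems above are consequences of the following one.

\begin{theorem}\label{thm:gap}
In each of the three settings above, almost every table $\rho_\omega$ has $\gamma_n(\rho_\omega)>0$ for all $n\ge2$. Moreover, as $n\to\infty$:
\begin{enumerate}
\item $\gamma_n(\rho_\omega)\ge\exp(-O(n))$ in the setting of Theorem \ref{thm:main};
\item $\gamma_n(\rho_\omega)\ge\exp(-o(n\varphi(n)))$ in the setting of Theorem \ref{thm:smooth}, for suitable weights;
\item $\gamma_n(\rho_\omega)\ge\exp(-O(n^{4d+3}))$ in the setting of Theorem \ref{thm:analytic}.
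\end{enumerate}
\end{theorem}

Let us explain the difficulty. A perturbation of the table near a point acts on every ray that hits that point. An orbit may return close to the same point many times, from unrelated directions, and the effects of these visits can cancel. Moreover the distances between the visits can be spread over about $n$ different scales. Treating the scales one after the other would lose a power at each step, and would give a doubly exponential bound.

We make no attempt to rule out close returns. We use them as constraints instead. A degenerate variation of the orbit either separates two very close vertices, and is then controlled by their distance, or it moves close vertices together, and is then detected by a perturbation of the table. The Hessian has at most $2d$ small eigenvalues, so only $2d+2$ scales have to be examined. A final perturbation changes the curvature at all vertices with the same sign, and so moves all the eigenvalues in the same direction. This last device is the one behind Wegner's estimate for random Schr\"odinger operators \cite{Weg}. The use of random series such as \eqref{eq:random}, together with a grid of initial conditions, follows \cite{KH}.

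\section{Preliminaries}

For $R\ge1$ let $\K_R$ be the set of tables with $\rho\ge1/R$, $\|\rho\|_{C^3}\le R$ and all principal curvatures at least $1/R$. Every table belongs to $\K_R$ for some integer $R$. In this section and in the next one, the constants $c,C>0$ depend only on $d$, on $R$ and on the weights. We write
\[ A\lesssim B\qquad\text{if}\qquad A\le e^{Cn}B. \]
In particular this notation absorbs all fixed powers of $n$.

\subsection{The billiard map}
Let $\nu$ be the outer unit normal of $\partial\Omega_\rho$, and let $X_\rho=\partial\Omega_\rho\times S^d$. For $(x,e)\in X_\rho$, let $x'=x+\tau e$ be the second intersection of the line $x+\R e$ with $\partial\Omega_\rho$, with $\tau=0$ if the line is tangent. We set
\[ T_\rho(x,e)=\big(x',\,e-2\langle e,\nu(x')\rangle\nu(x')\big). \]
The billiard map is the restriction of $T_\rho$ to the invariant set $\{\langle e,\nu\rangle\le0\}$. Since $T_\rho$ commutes with $(x,e)\mapsto(x,-e)$, its entropy on the closed manifold $X_\rho$ is $\htop(\rho)$. If $e_i$ is the unit vector from $x_i$ to $x_{i+1}$, an orbit satisfies $T_\rho(x_i,e_i)=(x_{i+1},e_{i+1})$. Thus $P_n(\rho)$ counts the fixed points of $T_\rho^n$ with $\langle e,\nu\rangle<0$.

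\begin{lemma}\label{lem:map}
Let $\rho,\rho'\in\K_R$.
\begin{enumerate}
\item $T_\rho$ is a $C^2$ diffeomorphism of $X_\rho$, which is analytic if $\rho$ is.
\item For $z\in X_\rho$ and $z'\in X_{\rho'}$ we have $|T_\rho z-T_{\rho'}z'|\le C\big(|z-z'|+\|\rho-\rho'\|_{C^1}\big)$.
\item Along an $n$-periodic orbit, $|x_{i+1}-x_i|\gtrsim1$ and $|\langle e_i,\nu(x_i)\rangle|\gtrsim1$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $F(x)=|x|^2/\rho(x/|x|)^2$ is homogeneous of degree two and equals $1$ on $\partial\Omega_\rho$. Away from the origin it satisfies $cI\le\nabla^2F\le CI$. Let
\[ G(x,e,\tau)=\int_0^1\langle\nabla F(x+t\tau e),e\rangle\,dt,\qquad\text{so that}\qquad \tau G=F(x+\tau e)-F(x). \]
As a function of $\tau$, $G$ increases with slope between $c/2$ and $C$, and its only zero is $\tau(x,e)$. Near this zero $G$ is as regular as $\nabla F$ is near $\partial\Omega_\rho$: use the first formula if $\tau(x,e)=0$, and the second one otherwise. Since $T_\rho$ is a composition of two involutions, (1) follows from the implicit function theorem. On bounded sets $G$ is Lipschitz in $(x,e)$, and $\nabla F$ changes by at most $C\|\rho-\rho'\|_{C^1}$ when $\rho$ is replaced by $\rho'$. This gives (2).

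The bounds on the slope also show that the length of a chord is comparable to $|\langle e,\nu\rangle|$ at each of its ends. Hence consecutive chords of an orbit have comparable lengths. The directions of the sides of a closed polygon do not lie in an open half-space, so $|e_i-e_{i-1}|=2|\langle e_i,\nu(x_i)\rangle|\ge1/n$ for some $i$. This proves (3).
\end{proof}

By (3), the set of $n$-periodic orbits is compact, and $\{\rho\in\K_R:\gamma_n(\rho)\le\gamma\}$ is closed in $C^3$ for every $\gamma\ge0$.

\subsection{The Hessian of the length}\label{sec:hess}
Fix an $n$-periodic orbit $u^*$ of a table $\rho^*\in\K_R$, and let
\[ V=\bigoplus_iT_{u_i^*}S^d\subset(\R^{d+1})^n. \]
Near $u^*$ we use the coordinates $y\in V$ given by $u_i(y_i)=y_i+\sqrt{1-|y_i|^2}\,u_i^*$. For a function $f$ on the sphere we write $f_i(y_i)=f(u_i(y_i))$. Then $L_\rho(y)=\cL(y,\rho_1(y_1),\dots,\rho_n(y_n))$, where
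\[ \cL(y,\zeta)=\sum_i\big|\zeta_{i+1}u_{i+1}(y_{i+1})-\zeta_iu_i(y_i)\big|. \]
Let $\zeta_i^*=\rho^*(u_i^*)$. By Lemma \ref{lem:map}(3), the derivatives of $\cL$ up to order three are $\lesssim1$ on a ball of radius $\gtrsim1$ around $(0,\zeta^*)$. The chain rule gives
\begin{equation}\label{eq:chain}
\nabla_iL_\rho=\partial_{y_i}\cL+(\partial_{\zeta_i}\cL)\,\nabla\rho_i,\qquad
\nabla^2L_\rho=\diag\big((\partial_{\zeta_i}\cL)\,\nabla^2\rho_i\big)+\mathcal R.
\end{equation}
Here $\mathcal R$ is a function of $y$, of the values $\rho_i(y_i)$ and of the gradients $\nabla\rho_i(y_i)$ only, and its Lipschitz constant is $\lesssim1$.

We denote by $H=\nabla^2L_{\rho^*}(0)$ the Hessian at the orbit, and we set $w_i=\partial_{\zeta_i}\cL(0,\zeta^*)$ and $W=\diag(w_iI)$. By the law of reflection,
\begin{equation}\label{eq:w}
2\ge w_i=\langle u_i^*,e_{i-1}-e_i\rangle=2\,|\langle e_i,\nu(x_i)\rangle|\,\langle u_i^*,\nu(x_i)\rangle\gtrsim1 .
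\end{equation}
It is essential for us that all the $w_i$ have the same sign.

\begin{lemma}\label{lem:corank}
There is $C_1$ such that $H$ has at most $2d$ eigenvalues in $[-e^{-C_1n},e^{-C_1n}]$.
\end{lemma}

\begin{proof}
Let $v\in V$, and let $x_i(t)$ and $e_i(t)$ be the vertices and the directions of the polygon with coordinates $y=tv$. The point $T(x_{i-1}(t),e_{i-1}(t))$ has the form $(x_i(t),\tilde e_i(t))$. The difference between the tangential parts of $\tilde e_i(t)$ and $e_i(t)$ is the gradient of the length with respect to $x_i$, so its norm is at most $Ct|Hv|+o(t)$. Both are unit vectors pointing inside, with normal components $\gtrsim1$ in modulus. Hence $|\tilde e_i(t)-e_i(t)|\lesssim t|Hv|+o(t)$. We compare this polygon with the orbit by applying Lemma \ref{lem:map}(2) at most $n$ times, and we let $t\to0$. This gives
\[ |v|\lesssim|Hv|+|v_1|+|v_2|. \]
Every subspace of dimension larger than $2d$ contains a unit vector with $v_1=v_2=0$, and the claim follows.
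\end{proof}

\begin{lemma}\label{lem:count}
Let $\rho\in\K_R$. Then $\gamma_{mn}(\rho)\le\gamma_n(\rho)$ for all $m\ge1$. If $\gamma_n(\rho)>0$, then
\[ P_n(\rho)\lesssim\gamma_n(\rho)^{-2d}\qquad\text{and}\qquad\big\|(d_zT_\rho^n-I)^{-1}\big\|\lesssim\gamma_n(\rho)^{-1} \]
for every point $z=(x_1,e_1)$ of an $n$-periodic orbit.
\end{lemma}

\begin{proof}
If we repeat an orbit and an eigenvector of its Hessian $m$ times, we get an eigenvector with the same eigenvalue. This proves the first claim.

Near an orbit we have $|\nabla L_\rho(y)-Hy|\lesssim|y|^2$, so distinct orbits are at distance $\gtrsim\gamma_n(\rho)$. By Lemma \ref{lem:map}(2) the same holds for their initial points in $X_\rho$. Since $\dim X_\rho=2d$, this bounds $P_n$.

Finally, let $\xi$ be a tangent vector at $z$ and $\beta=|d_zT^n\xi-\xi|$. Let $v_1,\dots,v_{n+2}$ be the induced variations of the first $n+2$ vertices. They satisfy the linearized law of reflection at the vertices $2,\dots,n+1$, and $|v_{n+1}-v_1|+|v_{n+2}-v_2|\le C\beta$. Therefore $v=(v_1,\dots,v_n)$ satisfies $|Hv|\lesssim\beta$, and $|\xi|\lesssim|v_1|+|v_2|\lesssim\beta/\gamma_n(\rho)$.
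\end{proof}

\subsection{Polynomial cutoffs}
Let $u\in(S^d)^n$ and $0<\delta<1/2$. Join two indices $i,l$ when $|u_i-u_l|\le\delta$, and call \emph{$\delta$-clusters} the connected components of the resulting graph. Points in the same cluster are at distance at most $n\delta$, and points in different clusters are at distance larger than $\delta$.

A \emph{cutoff} for a cluster $\cC$ is a polynomial $p$ on $\R^{d+1}$ with the following property. The partial derivatives of order $0,1,2$ of $p-1$ at the points $u_i$ with $i\in\cC$, and those of $p$ at the other points $u_l$, are at most $\delta$ in modulus.

\begin{lemma}\label{lem:cutoff}
Every $\delta$-cluster has:
\begin{enumerate}
\item a cutoff of degree at most $C\delta^{-4}$ with $\sup_{S^d}|p|\le2$;
\item a cutoff of degree at most $9n^2$ with $\sup_{S^d}|p|\le(4/\delta)^{9n^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Mollify at scale $\delta/4$ the indicator function of the $\delta/2$-neighborhood of the cluster. We get a function $0\le\chi\le1$ with $\|\chi\|_{C^3}\le C\delta^{-3}$, which equals $1$ near the points of the cluster and $0$ near the other points. By the Jackson theorem of \cite[Theorem 2]{BBL}, for every $D\ge2$ there is a polynomial $p$ of degree at most $D$ such that $\|\chi-p\|_{C^2}\le C\|\chi\|_{C^3}/D$ on the closed unit ball. This gives (1).

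For (2), set
\[ p_i(x)=\prod_{l\notin\cC}\left(\frac{\langle x-u_l,u_i-u_l\rangle}{|u_i-u_l|^2}\right)^3\quad(i\in\cC),\qquad p=1-\prod_{i\in\cC}(1-p_i)^3. \]
Then $p-1$ vanishes to third order at the points of the cluster, and $p$ vanishes to third order at the other points. Each fraction is at most $2/\delta$ in modulus on the sphere.
\end{proof}

\begin{definition}\label{def:adm}
A number $b\ge1$ is \emph{admissible} for $(n,\delta)$ if there is an integer $D\le\delta^{-b}$ such that every $\delta$-cluster of every $u\in(S^d)^n$ has a cutoff $p$ with
\[ \deg p\le D\qquad\text{and}\qquad\sup_{S^d}|p|\le a_{D+2}\,\delta^{-b}. \]
\end{definition}

\section{Quantitative nondegeneracy}

In this section $\rho_0\in C^3(S^d)$, and the series \eqref{eq:random} converges normally in $C^3$. We shall deduce Theorem \ref{thm:gap} from the following estimate.

\begin{proposition}\label{prop:key}
For every $R$ there is $C_0>0$ with the following property. Let $n\ge2$, $b\ge1$ and $\gamma=\exp(-C_0\,n\,b^{2d+1})$. If $b$ is admissible for $(n,\delta)$ for all $\delta\in[\gamma,e^{-n}]$, then
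\[ \mathbb P\big(\rho_\omega\in\K_R\ \text{ and }\ \gamma_n(\rho_\omega)\le\gamma\big)\le e^{-n}. \]
\end{proposition}

The proof uses two parameters. The first one is a number $A=A(d)\ge2$, which is chosen in Section \ref{sec:proofkey}. The second one is $\kappa=e^{-Kn}$, where $K$ is a large constant. The constants hidden in the symbol $\lesssim$ never depend on $K$ or on $b$. Hence, taking $K$ large, from an inequality $Z\lesssim B+\kappa Z$ we may conclude that $Z\lesssim B$. For $0\le j\le2d+1$ we set
\[ \theta_j=\kappa^{2d+2-j},\qquad\e_j=\theta_0^{\,(Ab)^j},\qquad\gamma=\e_{2d+1}. \]
The $\theta_j$ increase, the $\e_j$ decrease, and $\gamma$ has the form required in Proposition \ref{prop:key}.

\subsection{The choice of two scales}
We keep the notation of Section \ref{sec:hess}. Consider on $V$ the quadratic forms
\[ Q_j(v)=|Hv|^2+\sum_{|u_i^*-u_l^*|\le\e_j}|v_i-v_l|^2, \]
and let $N_j$ be the number of eigenvalues of $Q_j$ which are at most $\theta_j^2$. As $j$ grows, $Q_j$ decreases and $\theta_j$ increases, so $N_j$ is nondecreasing. Since $\theta_j\le\kappa$, Lemma \ref{lem:corank} gives $0\le N_j\le2d$. Therefore there is a smallest $j\le2d$ with $N_j=N_{j+1}$. We call it the \emph{level} of $(\rho^*,u^*)$, and we write
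\[ \delta=\e_j,\qquad\e=\e_{j+1}=\delta^{Ab},\qquad\theta=\theta_{j+1}. \]
Observe that $\gamma\le\e\le\delta\le\theta_j=\kappa\theta$.

\begin{lemma}\label{lem:scales}
There are a subspace $Y\subset V$ of dimension $q\le2d$, with orthogonal projection $\pi:V\to Y$, and a set $S$ of at most $2d$ pairs of indices, such that:
\begin{enumerate}
\item every $k\in Y$ satisfies $|Hk|\le\kappa\theta|k|$, and $|k_i-k_l|\le n\kappa\theta|k|$ whenever $i,l$ lie in the same $\delta$-cluster;
\item $|u_i^*-u_l^*|\le\e$ for all $(i,l)\in S$;
\item every $v\in V$ satisfies $|v|\lesssim|\pi v|+\theta^{-1}\big(|Hv|+\sum_{(i,l)\in S}|v_i-v_l|\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be spanned by the eigenvectors of $Q_j$ with eigenvalue at most $\theta_j^2$. Then $q=N_j$, and (1) is clear.

Let $v$ be a unit vector orthogonal to $Y$. The space $Y\oplus\R v$ has dimension larger than $N_{j+1}$, so it contains a unit vector on which the seminorm $\sqrt{Q_{j+1}}$ exceeds $\theta$. On the unit ball of $Y$ this seminorm is at most $\kappa\theta$. Hence $\sqrt{Q_{j+1}(v)}\ge\theta/2$. Applying this to the direction of $v-\pi v$, for an arbitrary $v\in V$, we get
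\begin{equation}\label{eq:coercive}
|v|\le2|\pi v|+2\theta^{-1}\sqrt{Q_{j+1}(v)}.
\end{equation}

It remains to discard all but $2d$ of the pairs that appear in $Q_{j+1}$. Let $E$ be spanned by the eigenvectors of $H$ with eigenvalue at most $e^{-C_1n}$ in modulus. Then $\dim E\le2d$ and $\mathrm{dist}(v,E)\lesssim|Hv|$ for all $v$. For the pairs with $|u_i^*-u_l^*|\le\e$, regard the coordinates of $v_i-v_l$ as linear forms on $E$. Among them choose a basis of their span whose determinant has maximal modulus. By Cramer's rule, each of the forms is a combination of the chosen ones with coefficients in $[-1,1]$. Let $S$ be the set of pairs from which the chosen forms come. Then
\[ \sqrt{Q_{j+1}(v)}\lesssim|Hv|+\sum_{(i,l)\in S}|v_i-v_l|\qquad\text{for all }v\in V, \]
and (3) follows from \eqref{eq:coercive}.
\end{proof}

\subsection{A family of perturbations with $q+1$ parameters}
Assume that $b$ is admissible for $(n,\delta)$, and let $D$ be as in Definition \ref{def:adm}. For each $\delta$-cluster $\cC$ of $u^*$ choose a cutoff $p_\cC$ as in that definition, and an index $c=c(\cC)\in\cC$. For $(t,k)\in\R\times Y$ define
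\[ \psi^{t,k}(u)=\sum_\cC p_\cC(u)\Big(\langle k_c,u-u_c^*\rangle+\frac t2\,|u-u_c^*|^2\Big). \]
This polynomial depends linearly on $(t,k)$ and has degree at most $D+2$. Its coefficients in the basis $\{Y_\alpha\}$ are bounded by its supremum on the sphere. Since the weights are nonincreasing, we can write
\begin{equation}\label{eq:cost}
\psi^{t,k}=\sum_{|\alpha|\le D+2}a_{|\alpha|}\,\Xi_\alpha(t,k)\,Y_\alpha,\qquad|\Xi_\alpha(t,k)|\lesssim\delta^{-b}(|t|+|k|).
\end{equation}
In particular $\|\psi^{t,k}\|_{C^3}\lesssim\delta^{-b}(|t|+|k|)$.

Let $\sigma=\delta^{b+1}$. We claim that $\psi=\psi^{t,k}$ satisfies, for every $i$ and for $|y_i|\lesssim\sigma$,
\begin{equation}\label{eq:jets}
|\psi_i(y_i)|+|\nabla\psi_i(y_i)-k_i|+\|\nabla^2\psi_i(y_i)-tI\|\lesssim\kappa\theta\,(|t|+|k|).
\end{equation}
By the $C^3$ bound it is enough to check this at $y_i=0$. By the definition of a cutoff, we may then replace $\psi$ with $g(u)=\langle k_c,u-u_c^*\rangle+t(1-\langle u,u_c^*\rangle)$, where $c$ represents the cluster of $i$. The gradient $\nabla g_i(0)$ is the projection of $k_c-tu_c^*$ on $T_{u_i^*}S^d$, and $\nabla^2g_i(0)=\langle tu_c^*-k_c,u_i^*\rangle I$. Since $|u_i^*-u_c^*|\le n\delta$ and $k_c\perp u_c^*$, the claim follows from Lemma \ref{lem:scales}(1).

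Fix a constant $C_2$, to be specified in Section \ref{sec:proofkey}, and an integer $1\le m\le dn$. We call $(\rho,y)$ a \emph{neighbor} of $(\rho^*,u^*)$ if:
\begin{itemize}
\item $\rho\in\K_R$ and $u=u(y)$ is an $n$-periodic orbit of $\rho$;
\item $\|\rho-\rho^*\|_{C^3}+|y|\le e^{C_2n}\sigma$;
\item $|u_i-u_l|\le\e$ for all $(i,l)\in S$;
\item the $m$-th eigenvalue, in increasing order, of the Hessian of $L_\rho$ at $u$ lies in $[-\gamma,\gamma]$.
\end{itemize}
Our coordinates are almost isometric, so by the min-max principle the $m$-th eigenvalue of the matrix $\nabla^2L_\rho(y)$ then lies in $[-2\gamma,2\gamma]$.

The next lemma says that, among neighbors, the $q+1$ parameters are determined by the $q$ coordinates $\pi y$, up to a very small error.

\begin{lemma}\label{lem:twopoint}
If $(\rho,y)$ and $(\rho',y')$ are neighbors of $(\rho^*,u^*)$ and $\rho'-\rho=\psi^{t,k}$, then
\[ |t|+|k|\lesssim|\pi y'-\pi y|+\e/\delta. \]
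\end{lemma}

\begin{proof}
Let $v=y'-y$ and $Z=|v|+|k|+|t|$. We use in turn the equations of the two orbits, the close pairs and the small eigenvalue.

On the segment from $y$ to $y'$ we have $\|\nabla^2L_\rho-H\|\lesssim\sigma$. Hence
\[ |\nabla L_\rho(y')-\nabla L_\rho(y)-Hv|\lesssim\sigma|v|. \]
On the other hand, \eqref{eq:chain} and \eqref{eq:jets} give
\[ |\nabla L_{\rho'}(y')-\nabla L_\rho(y')-Wk|\lesssim\kappa\theta(|t|+|k|). \]
Since $\nabla L_\rho(y)=\nabla L_{\rho'}(y')=0$ and $\sigma\le\kappa\theta$, we obtain $|Hv+Wk|\lesssim\kappa\theta Z$. The matrix $H$ is symmetric, so by \eqref{eq:w} and Lemma \ref{lem:scales}(1),
\[ |k|^2\lesssim\langle Wk,k\rangle=\langle Hv+Wk,k\rangle-\langle v,Hk\rangle\lesssim\kappa\theta Z|k|. \]
Consequently
\begin{equation}\label{eq:k}
|k|\lesssim\kappa\theta Z\qquad\text{and}\qquad|Hv|\lesssim\kappa\theta Z.
\end{equation}

Next, $|u_i(y_i')-u_i(y_i)-v_i|\lesssim\sigma|v|$ for all $i$. A pair $(i,l)\in S$ is $\e$-close in both orbits, so $|v_i-v_l|\lesssim\e+\sigma|v|$. Lemma \ref{lem:scales}(3) and \eqref{eq:k} now give
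\begin{equation}\label{eq:v}
|v|\lesssim|\pi v|+\e/\theta+\kappa Z.
\end{equation}

Finally, $\nabla^2L_\rho$ has Lipschitz constant $\lesssim1$, because $\|\rho\|_{C^3}\le R$. Together with \eqref{eq:chain} and \eqref{eq:jets}, this gives
\[ \|\nabla^2L_{\rho'}(y')-\nabla^2L_\rho(y)-tW\|\lesssim|v|+|k|+\kappa|t|. \]
Adding $tW$ to a symmetric matrix moves its $m$-th eigenvalue by at least $|t|\min_iw_i$. The $m$-th eigenvalues of our two Hessians differ by at most $4\gamma$. By \eqref{eq:w} we conclude that
\begin{equation}\label{eq:t}
|t|\lesssim\gamma+|v|+|k|+\kappa|t|.
\end{equation}

Combining \eqref{eq:k}, \eqref{eq:v} and \eqref{eq:t} we get $Z\lesssim|\pi v|+\e/\theta+\kappa Z$. The last term is absorbed, and $\theta\ge\delta$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}\label{sec:proofkey}
Call a pair $(\omega,u)$ \emph{bad} if $\rho_\omega\in\K_R$ and $u$ is an $n$-periodic orbit of $\rho_\omega$ whose Hessian has an eigenvalue in $[-\gamma,\gamma]$. Fix $j\le2d$, and let $\mathcal E_j$ be the set of those $\omega$ that belong to a bad pair of level $j$. It is measurable, being the projection of a Borel set. With $\delta,\e,\sigma,D$ as above, we shall prove that $\mathbb P(\mathcal E_j)\le\delta$. This is enough, since $(2d+1)\e_0\le e^{-n}$.

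Let $M\lesssim\delta^{-db}$ be the number of indices $\alpha$ with $|\alpha|\le D+2$. Freeze all the other coordinates of $\omega$, and divide $[-1,1]^M$ into equal cubes with side between $\sigma$ and $2\sigma$. By Fubini's theorem it suffices to bound the relative measure of $\mathcal E_j$ in one such cube $\mathcal Q$. For $\omega,\omega'\in\mathcal Q$ we have $\|\rho_\omega-\rho_{\omega'}\|_{C^3}\le C\sigma$.

To each bad pair of level $j$ with $\omega\in\mathcal Q$ we assign a \emph{type}. It consists of a set $S$ given by Lemma \ref{lem:scales}, the index $m$ of an eigenvalue in $[-\gamma,\gamma]$, and the cell containing $(x_1,e_1)$ in a grid of mesh $\sigma$ in $\R^{2d+2}$. Since $S$ has at most $2d$ elements, the number of types is $\lesssim\sigma^{-2d-2}$.

Fix a type which occurs, and a pair of this type, with table $\rho^*$ and orbit $u^*$. By Lemma \ref{lem:map}(2), applied at most $n$ times, every pair of the same type is a neighbor of $(\rho^*,u^*)$, for a suitable $C_2$ independent of $K$ and $b$. Let $\mathcal B$ be the compact set of those $\omega\in\mathcal Q$ for which some $(\rho_\omega,y)$ is a neighbor.

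Let $\Xi:\R\times Y\to\R^M$ be the linear map in \eqref{eq:cost}. We claim that for every $\omega\in\R^M$
\begin{equation}\label{eq:slice}
\mathrm{vol}_{q+1}\{(t,k)\,:\,\omega+\Xi(t,k)\in\mathcal B\}\lesssim\e/\delta.
\end{equation}
Indeed, to each point of this set associate the coordinates $y$ of one of the corresponding neighbors. Cover the unit ball of $Y$ with at most $(C\delta/\e)^q$ cubes of side $\e/\delta$. By Lemma \ref{lem:twopoint}, the points whose $\pi y$ lies in a given cube form a set of diameter $\lesssim\e/\delta$ in a space of dimension $q+1$. This proves \eqref{eq:slice}.

Let $U\subset\R\times Y$ be the ball of radius $\beta=\sigma\delta^{b+1}/M$ centered at the origin. By \eqref{eq:cost}, and since $\delta\le\kappa$, all the coordinates of $\Xi$ are at most $\sigma/M$ on $U$. Therefore $\mathcal B-\Xi(U)$ is contained in a cube of volume at most $(1+2/M)^M\,\mathrm{vol}(\mathcal Q)\le e^2\,\mathrm{vol}(\mathcal Q)$. Using \eqref{eq:slice},
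\[ \mathrm{vol}(\mathcal B)\,\mathrm{vol}(U)=\int_{\R^M}\int_U\mathbf 1_{\mathcal B}\big(\omega+\Xi(t,k)\big)\,dt\,dk\,d\omega\lesssim\frac\e\delta\,\mathrm{vol}(\mathcal Q). \]
Summing over the types we obtain
\[ \frac{\mathrm{vol}(\mathcal E_j\cap\mathcal Q)}{\mathrm{vol}(\mathcal Q)}\lesssim\frac\e\delta\,\beta^{-2d-1}\sigma^{-2d-2}\lesssim\e\,\delta^{-A'b}, \]
where $A'$ depends only on $d$. We choose $A=A'+2$. Since $\e=\delta^{Ab}$, the relative measure is $\lesssim\delta^2$, and hence at most $\delta$ when $K$ is large. \qed

\subsection{Proof of Theorem \ref{thm:gap}}
In each case we exhibit numbers $b_n$ that satisfy the hypothesis of Proposition \ref{prop:key} for every $R$ and all large $n$. The Borel--Cantelli lemma, applied for each integer $R$, then shows that almost every table satisfies
\[ \gamma_n(\rho_\omega)\ge\exp\big(-C\,n\,b_n^{2d+1}\big)\qquad\text{for all large }n. \]
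Since $\gamma_{mn}\le\gamma_n$ by Lemma \ref{lem:count}, it also follows that $\gamma_n(\rho_\omega)>0$ for every $n\ge2$.

(1) If $a_\ell=a(1+\ell)^{-s}$, Lemma \ref{lem:cutoff}(1) shows that a large constant $b$ is admissible for all $n$ and $\delta$.

(2) We may assume that $\varphi\ge1$ is nondecreasing. Let $b_n=\varphi(n)^{1/(2d+2)}$, so that $n\,b_n^{2d+1}=o(n\varphi(n))$. Let $n(\ell)$ be the smallest $n$ with $\ell\le e^{5n\varphi(n)}$, and define
\[ a_\ell=a\,(1+\ell)^{-b_{n(\ell)}/7}. \]
These weights are nonincreasing and decay faster than every power. Let $n$ be large and $e^{-n\varphi(n)}\le\delta\le e^{-n}$; this range contains the one in Proposition \ref{prop:key}. The degree $D$ in Lemma \ref{lem:cutoff}(1) satisfies $D+3\le\delta^{-5}\le e^{5n\varphi(n)}$. Hence $a_{D+2}\ge a\,\delta^{5b_n/7}\ge2\delta^{b_n}$, and $b_n$ is admissible.

(3) If $a_\ell=ae^{-s\ell}$, Lemma \ref{lem:cutoff}(2) shows that $b_n=Cn^2$ is admissible for all $\delta$. In this case $n\,b_n^{2d+1}=O(n^{4d+3})$. \qed

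\section{How many periodic orbits does a convex billiard have?}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:smooth}}
By Lemma \ref{lem:count}, $P_n(\rho_\omega)\le e^{Cn}\gamma_n(\rho_\omega)^{-2d}$. The two statements follow from parts (1) and (2) of Theorem \ref{thm:gap}. \qed

\subsection{Proof of Theorem \ref{thm:analytic}}
For analytic tables the separation between the orbits is too small to be used directly. Instead we replace the equations for the periodic points with polynomial ones, of a degree dictated by the distance from degeneracy, and we count the solutions algebraically. This way of bounding a regular zero set is used in \cite{Yom85} and \cite{LS}.

Recall that the Bowen ball $B_n(z,\epsilon)$ of a map $T$ is the set of points $z'$ such that $\mathrm{dist}(T^iz,T^iz')<\epsilon$ for $0\le i<n$. We need the following two results.

\begin{theorem}[Yomdin \cite{Yom87}, Gromov \cite{Gro}; see \cite{Buz} for this form]\label{thm:yomdin}
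Let $T$ be a $C^\infty$ map of a closed Riemannian manifold $X$, and let $\eta>0$. There are $\epsilon,C>0$ such that every ball $B_n(z,\epsilon)$ is covered by the images of at most $Ce^{\eta n}$ maps $\phi:[0,1]^{\dim X}\to X$ for which $T^i\circ\phi$ is $1$-Lipschitz for all $0\le i<n$.
\end{theorem}

\begin{theorem}[Katok \cite{Kat}, see also \cite{KM}]\label{thm:katok}
A $C^2$ diffeomorphism of a closed surface with topological entropy $h>0$ has hyperbolic horseshoes with entropy arbitrarily close to $h$.
\end{theorem}

Fix an analytic table $\rho$ that satisfies the conclusion of Theorem \ref{thm:gap}(3), and write $T=T_\rho$, $X=X_\rho$ and $h=\htop(\rho)$. From now on the constants may depend on $\rho$, and $n$ is large. Choose times $0=t_0<t_1<\dots<t_N=n$ with $N\le2\sqrt n$ and $t_{i+1}-t_i\le\sqrt n$.

Translating the charts of a finite analytic atlas, we get a chart centered at each point of $X$. In the charts at $z$ and $Tz$, the map $T$ extends holomorphically to a polydisk of fixed radius, with uniformly bounded derivative. By composition, there is $\varrho=e^{-C\sqrt n}$ with the following property: for $t\le\sqrt n$, in the charts at $z$ and $T^tz$, the map $T^t$ is holomorphic and bounded by $1$ on the polydisk of radius $\varrho$.

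Let $\eta>0$, and let $\epsilon$ be given by Theorem \ref{thm:yomdin}. The manifold $X$ is covered by at most $e^{(h+\eta)n}$ balls $B_n(z,\epsilon)$. Apply Theorem \ref{thm:yomdin} to each of them, and subdivide the domain of each map $\phi$ into cubes of diameter at most $c\varrho$, with $c$ small. In this way the $n$-periodic orbits are divided into at most
\begin{equation}\label{eq:classes}
C\,e^{(h+2\eta)n}\varrho^{-2d}
\end{equation}
classes, and two orbits in the same class stay within distance $c\varrho$ at all times.

Fix a class and a point $z$ of one of its orbits, taken at time $0$. Let $G_i$ be the map $T^{t_{i+1}-t_i}$, written in the charts at $T^{t_i}z$ and $T^{t_{i+1}}z$. The orbits of the class give distinct zeros, with sup norm at most $\varrho/4$, of the map
\[ \Phi(\xi)=\big(G_i(\xi_i)-\xi_{i+1}\big)_{i\in\mathbb Z/N},\qquad\xi\in(\R^{2d})^N. \]
Let $\Lambda=\exp(n^{4d+4})$, and use sup norms. To invert $d\Phi$ at one of these zeros, we eliminate $\xi_1,\dots,\xi_{N-1}$ and invert $dT^n-I$. By Lemma \ref{lem:count} and Theorem \ref{thm:gap}(3), the inverse has norm at most $e^{Cn}\gamma_n(\rho)^{-1}\le\Lambda$. By Cauchy's estimates, $\|d^2\Phi\|\le\Lambda$ on the polydisk of radius $\varrho/2$. Thus, if $\xi^0$ is one of our zeros,
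\[ \|d\Phi(\xi^0)^{-1}d\Phi(\xi)-I\|\le\tfrac14\qquad\text{for }|\xi-\xi^0|\le\tfrac14\Lambda^{-2}. \]
In particular our zeros are at mutual distance larger than $\frac14\Lambda^{-2}$.

Let $\tilde\Phi$ be obtained from $\Phi$ by replacing each $G_i$ with its Taylor polynomial of degree $D=n^{4d+5}$. On the polydisk of radius $\varrho/2$, Cauchy's estimates give
\[ \|\tilde\Phi-\Phi\|_{C^1}\le C\varrho^{-1}(3/4)^D\le\Lambda^{-4}. \]
On the ball of radius $\frac14\Lambda^{-2}$ around $\xi^0$, the map $\xi\mapsto\xi-d\Phi(\xi^0)^{-1}\tilde\Phi(\xi)$ has derivative of norm at most $1/2$, and it moves $\xi^0$ by at most $\Lambda^{-3}$. Hence $\tilde\Phi$ has a nondegenerate zero within distance $2\Lambda^{-3}$ of $\xi^0$, and distinct orbits give distinct zeros. By B\'ezout's theorem, the class contains at most
\[ D^{2dN}\le\exp\big(C\sqrt n\log n\big) \]
orbits. Together with \eqref{eq:classes} this gives $\limsup\frac1n\log P_n(\rho)\le h+2\eta$. Since $\eta$ is arbitrary, \eqref{eq:bowen} follows.

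Assume finally that $d=1$. We have $P_n\ge1$ for every even $n$, because a diameter of the table is a periodic orbit. Hence equality holds in \eqref{eq:bowen} if $h=0$. If $h>0$, Theorem \ref{thm:katok} provides horseshoes whose periodic points have growth rate arbitrarily close to $h$. These points are hyperbolic, so they do not lie on the curves $\{\langle e,\nu\rangle=0\}$, which consist of fixed points of $T$. By the symmetry $(x,e)\mapsto(x,-e)$, the number of those of period $n$ is at most $2P_n(\rho)$. This proves the opposite inequality. \qed

\end{document}
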